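\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Code}{\mathsf{Code}}
\newcommand{\Guess}{\mathsf{Guess}}
\newcommand{\strip}{\mathsf{strip}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\Scan}{\mathsf{Scan}}
\newcommand{\Find}{\mathsf{Find}}
\newcommand{\Secure}{\mathsf{Secure}}
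\newcommand{\Mult}{\mathsf{Multiply}}

\title{Quasi-Polynomial-Time Pseudodeterministic Construction of Primes\\ on All Input Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Lu, Oliveira, Ren and Santhanam gave a randomized polynomial-time algorithm that outputs a canonical $n$-bit prime for infinitely many $n$. They left open whether even subexponential time suffices for all $n$. We prove, unconditionally, that quasi-polynomial time suffices.

More generally, given \emph{any} Boolean circuit of size $s$ that accepts at least half of its inputs, a canonical accepted input can be found in randomized time $2^{(\log s)^{O(1)}}$. The proof replaces the win-win argument across input lengths by a descent on a single length. It combines a reconstructive hitting set generator of near-linear size with a way to check a large batch of circuit evaluations using tables much shorter than the batch.
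\end{abstract}

\tableofcontents

\section{Introduction}

Can two people who do not communicate quickly arrive at the same $n$-bit prime? Each can find \emph{some} prime in polynomial time by sampling and testing \cite{AKS}, but they will almost surely find different ones. A deterministic algorithm would settle the matter, and either Cram\'er's conjecture or strong circuit lower bounds \cite{IW97} would supply a fast one. The unconditional method of Lagarias and Odlyzko \cite{LO}, however, takes time $2^{n/2+o(n)}$.

Gat and Goldwasser \cite{GG} asked instead for a \emph{pseudodeterministic} algorithm: one that tosses coins, yet returns one fixed answer with high probability. Oliveira and Santhanam \cite{OS} achieved this in subexponential time, and Chen, Lu, Oliveira, Ren and Santhanam \cite{CLORS} in polynomial time. Both results apply to every dense property in $\mathsf P$.

Both also hold only for infinitely many $n$. The user cannot choose the length, and in \cite{CLORS} consecutive successful lengths may be exponentially far apart. That paper records as open the problem of handling all lengths, even in subexponential time.

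\subsection{Our Results}

We handle all lengths in quasi-polynomial time. In fact the property need not be fixed in advance. It can be part of the input.

\begin{theorem}[Canonical solutions for dense circuits]\label{thm:main}
There are a constant $c$ and a randomized algorithm with the following behavior. Let $C$ be a Boolean circuit of size $s\ge4$ that accepts at least half of its inputs. There is a string $x_C$ with $C(x_C)=1$ such that the algorithm, given $C$, runs in time $2^{(\log s)^c}$ and outputs $x_C$ with probability at least $1-2^{-s}$.
\end{theorem}

Density $1/t$ reduces to density $1/2$: test $t$ independent strings, accept if one of them has the property, and return the first such string in $x_C$. This gives the following.

\begin{corollary}[Worst-case pseudodeterministic search]
Let $R(x,y)$ be decidable in deterministic polynomial time, and let $p$ be a polynomial. A randomized quasi-polynomial-time algorithm outputs a canonical $y$ with $R(x,y)=1$, with high probability, on every $x$ for which at least a $1/p(|x|)$ fraction of the $y\in\{0,1\}^{p(|x|)}$ satisfy $R(x,y)=1$.
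\end{corollary}

This covers every dense property in $\mathsf P$ on every length, and witness search for every yes-instance of every $\mathsf{RP}$ algorithm. Chebyshev's estimates and the AKS test give the case of primes.

\begin{corollary}[Canonical primes of every length]
A randomized algorithm, given any $n\ge2$, runs in time $2^{(\log n)^{O(1)}}$ and with high probability outputs a canonical $n$-bit prime. In the same time one can find a canonical prime in $[N,2N)$ for any given $n$-bit integer $N$.
\end{corollary}

We do not obtain polynomial time on all lengths, so that form of the question of \cite{GG} remains open. We have not tried to make $c$ small.

\subsection{Proof Ideas}

\paragraph{Why earlier arguments miss lengths.}
A reconstructive hitting set generator turns a table $f$ into a list $\Gen(f)$ of candidate strings. If $C$ rejects them all, then $f$ can be \emph{learned}: a few values of $f$, together with $C$, give a small circuit for $f$. Learning the layers of a long computation one after another simulates it quickly \cite{IW01,CT}. In \cite{CLORS} the other outcome, an accepted candidate, counts as progress because the candidates are longer than the strings first sought. So the argument, rather than the user, chooses the length.

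On a single length two things go wrong. The list is longer than the computation it came from. Also, learning may succeed with some intermediate probability when a few candidates are accepted, so branching on its success is not canonical.

\paragraph{A list that checks itself.}
Given a collection $F_0$ of tables, consider the computation that evaluates $C$ on all candidates of $F_0$. We arrange that simulating it requires learning only a collection $F_1$ of \emph{half} the size of $F_0$. Checking the candidates of $F_1$ requires $F_2$, and so on, down to a collection that can be written out. Call $F_0$ \emph{clean} if no candidate of any $F_i$ is accepted.

Cleanliness can be decided with tiny error on every input. Try to learn $F_1,F_2,\dots$ in turn. If learning fails, some candidate is accepted. If it succeeds throughout, the simulated computations tell us exactly whether any candidate is accepted.

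\paragraph{Descent.}
We start from a collection whose candidates include every string, so it is not clean. From an unclean collection we either move to the first of certain smaller collections that is unclean, or find them all clean. In the second case we can learn enough to locate an accepted candidate. The pieces of a table are always examined before anything derived from it, which keeps the cost of accessing the current table from growing. This order is inspired by Li's post-order traversal \cite{Li}, which removed the infinitely-often restriction for range avoidance with an $\mathsf{NP}$ oracle.

\subsection{Technical Overview}

For $F_1$ to be smaller than $F_0$, the generator must lengthen tables very little, and checking must shorten them by more.

\paragraph{A generator of near-linear size.}
The generators of \cite{NW,SU} lose at least a polynomial in the table length when reconstruction has to be very fast. Ours loses a factor $2^{O(\log^3 n)}$ on tables of length about $2^n$. It cuts a table into long rows. Recursively, each row has a huge family of short sketches, and almost any one of them reveals the row. We then apply a Nisan--Wigderson step to the rows, using a \emph{different} sketch for each seed of that step. The seeds thereby cost nothing extra. The step combines the direct product argument of \cite{IW97}, the recursion on the advice from \cite{ISW}, and the distance amplification of \cite{ABNNR}. For the related problem of approximate local list decoding at high rate, see \cite{DHIP}.

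\paragraph{Checking with short tables.}
The value of a gate of $C$ on a given candidate can be recomputed on demand. So we encode the table of these values with a systematic code of rate very close to one, and learn only its parity symbols. Linear gates respect the code. For a product $ab$, we encode $a$ and $b$ on a group covered by two kinds of lines. On the first kind $a$ is constant and $b$ has slightly less than full degree. On the second kind the roles are exchanged. The product has distance on every line, and lifted Reed--Solomon codes \cite{GKS} show that few parity symbols are needed.

This is a form of fault-tolerant computation \cite{Spi,ABGNV} with code switching \cite{RR}. It also uses abelian lifts of Tanner codes \cite{PK} and nested constraints \cite{KM}. Codes with a multiplication property on coset geometries appear in \cite{DLZ,KT}. The recent preprint \cite{MLTC} also uses lifted codes to bound the rate of such codes.

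\paragraph{Further remarks.}
The algorithm uses the gates of $C$. Some such use is necessary, since no comparable algorithm exists with oracle access alone \cite{GGR,GIPS}. Nothing is promised when $C$ is sparse. The lower bounds for partial functions in \cite{GHRSSY,Wat} concern algorithms that must behave canonically outside the promise as well.

\section{Preliminaries}

\subsection{Conventions and Parameters}

By adding unused inputs, assume that $C$ has $n$ inputs and at most $n$ NAND gates, where $s\le n=O(s)$ and $n$ exceeds a large constant. A \emph{solution} is a string accepted by $C$. Let $L$ be the power of two in $[\log n,2\log n)$.

A quantity is \emph{moderate} if it is at most $2^{L^{O(1)}}$, and an algorithm is \emph{efficient} if its running time is moderate. \emph{With high probability} means with probability $1-2^{-\Omega(n^2)}$, so a union bound over moderately many events is harmless. All codes, maps and orderings are fixed deterministically from $C$. Put
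\[
\eps=2^{-L^4},\quad q=2^{L^6},\quad \eps'=2^{-L^8},\quad D=2^{L^9},\quad \eta=2^{-L^9},\quad w=L^{10},\quad k=L+4 .
\]
Let $W=\{0,1\}^w$ and $\F=\GF(2^w)\supseteq\F_q$. Elements of $\F$ are written as $w$ bits in a basis containing $1$. The \emph{scales} are
\[
s_0=\dots=s_3=0,\qquad s_i=s_{i-1}+(2^{i+1}-16)L^6\quad(4\le i\le k).
\]
They satisfy $s_k\ge n$ and $s_{i+1}\le4(s_i+w)$.

\subsection{Tables}

A \emph{table} of \emph{level} $\ell\le n$ with \emph{fiber} $Y$ is a function $f\colon\F_2^\ell\times Y\to\F_2$, where $|Y|$ is moderate. Its value at the \emph{point} $x$ is the vector $f(x)\in\F_2^Y$. Two tables are \emph{$\tau$-close} if their values differ on at most a $\tau$ fraction of points. At level $0$, tables that are $\tau$-close with $\tau<1$ are equal.

If $Y=Y_1\times Y_2$, fixing an element of $Y_2$ gives a \emph{$Y_1$-piece} of $f$. We reorder the factors of a fiber freely. Fixing the last $\ell-j$ coordinates of $x$ gives a \emph{$j$-block}. The two $(\ell-1)$-blocks are the \emph{halves}.

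A table $g$ is \emph{local} in $f_1,f_2,\dots$ if $g(x)$ is efficiently computable from the values $f_i(\alpha(x))$, with $\alpha$ ranging over a fixed moderate list of affine bijections. Errors in the $f_i$ then grow by at most a moderate factor. A \emph{convolution} is a map $(\Phi f)(x)=\sum_\gamma K_\gamma f(x+\gamma)$ with moderately many binary matrices $K_\gamma$.

\subsection{Codes}

\begin{definition}
A linear space of tables is \emph{$\zeta$-correctable} if, whenever $1/\tau$ is moderate, an efficient deterministic algorithm turns oracle access to any table $\zeta$-close to a member $f$ into access to a table $\tau$-close to $f$. \emph{Correctable} means $\eta$-correctable.
\end{definition}

Tables all of whose pieces lie in a $\zeta$-correctable space again form such a space: correct each piece to higher accuracy.

\begin{definition}
A table of level $\ell$ with fiber $\Theta\times\{0,1\}^{w'}$ is \emph{laddered} if, for each scale $a\le\ell/2$, one known correctable space contains all $\Theta$-pieces of all its $a$-blocks.
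\end{definition}

The next lemma is proved in Section~\ref{sec:std}.

\begin{lemma}[Standard codes]\label{lem:std}
There are a set $E$ of size $wD^2$, a subset $M$ of half that size, and correctable spaces $\cS_\ell$ of tables of level $\ell$ with fiber $E$, such that:
\begin{enumerate}
\item $\cS_\ell$ is invariant under translations, and the halves of its members lie in $\cS_{\ell-1}$.
\item A nonzero member of $\cS_\ell$ is nonzero on more than an $\eta$ fraction of points.
\item A linear map $\Enc$, commuting with translations, extends each table with fiber $M$ to a member of $\cS_\ell$. If $f$ is an affine function of $x$, then so is $\Enc(f)$, and it is efficiently computable.
\end{enumerate}
\end{lemma}

A table with fiber $E\times Y$ is \emph{protected} if its $E$-pieces lie in $\cS_\ell$. It is \emph{safe} if both halves are protected, or if its level is $0$. Protected tables are safe. Both properties survive sums and translations. We apply $\Enc$ piece by piece to tables with fiber $M\times Y$. We write $\strip(f)$ for $f$ with all entries outside $M\times Y$ set to zero.

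\section{Pseudodeterministic Search for Dense Circuits}\label{sec:main}

We prove Theorem~\ref{thm:main} from two results. The first is proved in Section~\ref{sec:gen}.

\begin{theorem}[Near-linear generator]\label{thm:gen}
There is $\beta=2^{O(L^3)}$ such that the following holds. Let $\ell\le n$, and let $|\Theta|\le2^w$ be a power of two. There is a linear map $\Gen$ on tables of level $\ell$ with fiber $\Theta\times W$, with these properties.
\begin{description}
\item[(Generator.)] $\Gen(f)$ is a table of level $\ell$ whose value at each point is a list of at most $\beta|\Theta\times W|$ strings of length $n$. It has an efficiently computable description $\Gen(f)=\sum_\alpha\Phi_\alpha(f\circ\alpha)$, with at most $\beta$ invertible linear maps $\alpha$ and convolutions $\Phi_\alpha$.
\item[(Reconstruction.)] An efficient randomized algorithm reads $f$ nonadaptively at a moderate number $R$ of points, each uniformly distributed, and outputs a circuit. If $f$ is laddered and $\Gen(f)$ contains no solution, then with probability at least $0.99$ this circuit is $(\eta/100)$-close to $f$.
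\end{description}
\end{theorem}

Section~\ref{sec:der} specifies a set $\Theta'$ whose size is a power of two and is $2^{O(L^9)}$. Put $Z=\Theta'\times W$ and $\Omega=E\times Z$. A \emph{component} is a protected table with fiber $\Omega$. Components are laddered, with $\Theta=E\times\Theta'$, and their blocks are components.

\begin{definition}
A \emph{derivation} from given input tables of level $\ell\ge1$ is an efficiently described sequence of tables of level $\ell$. Each has a fiber of the form $\Omega\times Y$ and is local in the inputs and the earlier tables. Each is of one of two designated kinds.
\begin{itemize}
\item It is safe.
\item It is \emph{exposed}. This means that it equals $\strip(T)$ for a safe table $T$ of the derivation, possibly a later one, and that each of its $\Omega$-pieces lies in a known correctable space and has laddered halves.
\end{itemize}
The \emph{width} is the sum of the fiber sizes of the safe tables. The derivation \emph{yields} $\Enc(a)$ if each entry of $\Enc(a)(x)$ outside $M$ is either zero or a specified entry of $T(x)$ for a safe $T$.
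\end{definition}

The second result is proved in Section~\ref{sec:der}. It involves a set $\Lambda=M\times\Lambda'$, where $Z$ is a factor of $\Lambda'$. A \emph{register} is a table with fiber $\Lambda$. A \emph{form} of a register $a$ is a safe table with fiber $E\times\Lambda'$ that extends $a$. The \emph{halfwise product} of forms of $a$ and $b$ is the table whose halves are the encodings, by $\Enc$, of the halves of the pointwise product $ab$.

\begin{theorem}[Narrow derivations]\label{thm:der}
There are such a set $\Lambda$ of moderate size and $\sigma=2^{-\Omega(L^4)}$ for which the following hold at every level $1\le\ell\le n$.
\begin{description}
\item[(Loading.)] From a safe table with fiber $E\times\Lambda$, a derivation of width at most $\sigma|E||\Lambda|$ with no exposed tables yields $\Enc(a)$ for every $\Lambda$-piece $a$.
\item[(Recoding.)] From a form of $a$, and for any affine bijection $\alpha$, a derivation of width at most $\sigma|\Lambda|$ with no exposed tables yields $\Enc(a\circ\alpha)$.
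\item[(Multiplication.)] From forms of $a$ and $b$, a derivation of width at most $\sigma|\Lambda|$ yields $\Enc(ab)$.
\item[(Downward self-reducibility.)] The safe tables of the multiplication derivation all occur in a second efficiently described sequence, which consists of safe tables with fibers $\Omega\times Y$. Each table in it is local in the two inputs and the earlier tables, or is the halfwise product of two earlier forms.
\end{description}
\end{theorem}

\subsection{Clean Bundles}

The \emph{candidates} of a component $f$ are:
\begin{itemize}
\item the strings in $\Gen(f')$ for every block $f'$ of $f$, including $f$ itself;
\item the strings in $\Gen(\strip(f))$;
\item for each point $x$, the string formed by $n$ fixed entries of $f(x)$ in $M\times Z$.
\end{itemize}
A \emph{bundle} is a protected table with fiber $\Omega\times\Lambda$, that is, a tuple of $|\Lambda|$ components. Its candidates are those of its components.

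Let $\Delta$ be a derivation of level $\ell$ and width at most $|\Omega||\Lambda|/2$. The halves of the $\Omega$-pieces of its safe tables are at most $|\Lambda|$ components. Padding with zeros gives a bundle $\nxt(\Delta)$ of level $\ell-1$.

For a bundle $F$ of level $\ell\ge1$, we define a derivation $\Scan(F)$ that evaluates $C$ on all candidates. View $F$ as $|\Omega|$ registers $a_\omega$. Each component has at most $(n+3)\beta|\Omega|$ candidates per point. Fix an index in this list and a bit of that candidate. As a function of the point and the component, this bit is a register. By Theorem~\ref{thm:gen}, it is a sum of moderately many translates of registers $a_\omega\circ\alpha$, and at most $(n+3)\beta$ maps $\alpha$ occur in all.

First load the $a_\omega$. Then recode each under each $\alpha$. Since $\Enc$ is linear and commutes with translations, this gives the encodings of all candidate bits. Finally, for each candidate index and each gate of $C$ in turn, apply multiplication and use $\Enc(1+ab)=\Enc(1)+\Enc(ab)$. We call the registers of the output gate the \emph{output registers}.

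Each encoding used here is local in $F$ and the earlier tables, regardless of the depth of $C$. Its entries in $M$ are obtained by computing a candidate from $F$ and evaluating $C$ on it, and its other entries are read from safe tables. The width is
\begin{equation}\label{eq:shrink}
O(n^2\beta\sigma)\,|\Omega||\Lambda|\le|\Omega||\Lambda|/2 ,
\end{equation}
because $\beta=2^{O(L^3)}$ and $\sigma=2^{-\Omega(L^4)}$.

\begin{definition}
A bundle $F$ is \emph{clean} if none of its candidates is a solution and, when its level is positive, $\nxt(\Scan(F))$ is clean.
\end{definition}

\subsection{Learning Tables and Deciding Cleanliness}

Let $\tau_1=\eta/(200R)$. An \emph{approximation} of a table is an oracle that is $\tau$-close to it on every $\Omega$-piece. We choose $\tau\le\tau_1$, with $1/\tau$ moderate, so that every table and encoding in the derivations above is $\tau_1$-close to correct when computed locally from approximations. An \emph{exact} oracle or circuit is a randomized one that is correct with high probability at every point.

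\begin{lemma}\label{lem:learn}
The following can be done efficiently and with high probability. The size of the output circuit has a fixed moderate bound, independent of the cost of the oracle.
\begin{enumerate}
\item Given an oracle $2\tau_1$-close to a laddered $f$ with fiber $\Omega$ such that $\Gen(f)$ contains no solution, find a circuit $(\eta/4)$-close to $f$.
\item Given an oracle $\tau_1$-close to a component $f$ none of whose candidates is a solution, find an exact circuit for $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), reconstruction reads a wrong value with probability at most $2R\tau_1<0.01$. Run it $n^2$ times and take the bitwise majority. With high probability, three quarters of the circuits are $(\eta/100)$-close to $f$. The majority is then $(4\eta/100)$-close.

For (2), use (1) and correction to get a circuit $\tau_1$-close to $f$. The exact circuit contains this circuit. On input $x$, it restricts to the half containing $x$, where the error is at most $2\tau_1$. It applies (1) and correction to get a new circuit $\tau_1$-close to that half, and discards the old one. It repeats until level $0$, where closeness is equality. Circuit sizes do not grow along the way.
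\end{proof}

\begin{lemma}\label{lem:run}
Let $\Delta$ be a scan or a multiplication derivation, with approximations of its inputs given. Efficiently and with high probability, we can either report correctly that $\nxt(\Delta)$ is unclean, or find approximations of all tables of $\Delta$ and of $\nxt(\Delta)$. These are circuits whose size has a fixed moderate bound.
\end{lemma}
\begin{proof}
Process the tables in order. Locality gives an oracle $\tau_1$-close to the current one. For each half of each $\Omega$-piece, run the algorithm of Lemma~\ref{lem:learn}(1). Estimate by sampling, to within $\eta/10$, the distance of its output from the oracle.

If an estimate exceeds $\eta/2$, report unclean. This is correct with high probability, because the half is a component of $\nxt(\Delta)$ or the strip of one, so its generator outputs are candidates of $\nxt(\Delta)$. Otherwise all these circuits are $\eta$-close to the truth. Correct them to accuracy $\tau$, half by half for safe tables and piece by piece for exposed ones.
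\end{proof}

\begin{lemma}\label{lem:test}
Given an approximation of any bundle $F$, we can decide efficiently and with high probability whether $F$ is clean.
\end{lemma}
\begin{proof}
At level $0$, list the candidates. Otherwise apply Lemma~\ref{lem:run} to $\Scan(F)$, and answer unclean if it so reports. If it does not, we have oracles $\tau_1$-close to $\Enc(z)$ for all output registers $z$. By Lemma~\ref{lem:std}(2), sampling decides whether $z=0$. If some $z$ is nonzero, answer unclean. Otherwise continue with $\nxt(\Scan(F))$.
\end{proof}

\subsection{The Algorithm}

There are three procedures. Each receives its input tables as exact oracles, and decides cleanliness by Lemma~\ref{lem:test}. The procedure $\Find$ never returns: it ends the whole algorithm with a solution.

\paragraph{$\Secure(T)$, for a safe $T$, returns an exact circuit for $T$.}
At level $0$, write $T$ down. Otherwise consider in order the halves $f$ of the $\Omega$-pieces of $T$. If the bundle $(f,0,\dots,0)$ is unclean, call $\Find$ on it. If it is clean, learn $f$ by Lemma~\ref{lem:learn}(2).

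\paragraph{$\Mult$, for two forms of level $\ell\ge1$, returns exact circuits for the safe tables of their multiplication derivation $\Delta$.}
\begin{enumerate}
\item Secure both forms.
\item Decide whether $\nxt(\Delta)$ is clean, using Lemmas~\ref{lem:run} and~\ref{lem:test}. If so, apply Lemma~\ref{lem:learn}(2) to its components and return.
\item Otherwise secure, in order, the tables of the sequence given by downward self-reducibility. Obtain each halfwise product by two calls to $\Mult$ at level $\ell-1$, or directly if $\ell=1$. This gives an exact oracle for the unclean bundle $\nxt(\Delta)$. Call $\Find$ on it.
\end{enumerate}

\paragraph{$\Find(F)$, for an unclean bundle $F$.}
At level $0$, output the first candidate that is a solution. At a positive level:
\begin{enumerate}
\item Secure $F$.
\item Go through $\Scan(F)$. Secure each table of each loading and recoding, and call $\Mult$ for each multiplication.
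\item Test the encoded output registers by sampling. If all are zero, then $\nxt(\Scan(F))$ is unclean. Call $\Find$ on it.
\item Otherwise let $z$ be the first nonzero output register. A half of $\Enc(z)$ is a form of the corresponding half $z'$ of $z$. Recode it under the identity, securing each table, and sample $\Enc(z')$ to decide whether $z'=0$. (At level $0$, read $z'$ directly.) Continue with the first nonzero half until a point with $z(x)\ne0$ is reached. Output the candidate belonging to the first nonzero entry there.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the table of level $n$ with fiber $M\times Z$ whose $n$ fixed entries at $x$ spell $x$, and whose other entries vanish. Let $f$ be its encoding, which is efficiently computable by Lemma~\ref{lem:std}(3). Every string is a candidate of $f$, so $(f,0,\dots,0)$ is unclean. Run $\Find$ on this bundle.

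\emph{Canonicity.} Suppose that none of the high-probability events fails. The learned circuits depend on the coins, but the tables they represent do not. Every branch depends only on whether a specified bundle is clean or a specified table is zero. By induction, the sequence of calls, their input tables and the output depend on $C$ alone. The output is a solution by construction.

\emph{Cost of the oracles.} Circuits returned by $\Secure$ and $\Mult$ have a fixed moderate size bound. Both $\Find$ and $\Mult$ begin by securing their inputs. Every oracle they create afterwards is local in returned circuits, or is a restriction of such an oracle, so its cost has a second fixed moderate bound. The procedure $\Secure$ passes on only a restriction of its own oracle, padded with zeros, which adds to the cost without multiplying it.

\emph{Number of calls.} A call that returns makes only cleanliness tests and learning steps, apart from the two initial calls in $\Mult$. It is therefore efficient. A call that does not return makes moderately many calls that do, and at most one that does not. Along this single chain the level drops at least once in any three steps, so the chain has length $O(n)$.

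The total time is thus moderate, and the failure probability is $2^{-\Omega(n^2)}\le2^{-s}$. A clock enforces the time bound on the failing runs.
\end{proof}

\section{A Near-Linear Generator with Uniform Learning Reconstruction}\label{sec:gen}

This section proves Theorem~\ref{thm:gen}.

\subsection{Technical Tools}

\begin{fact}[\cite{Jus}]\label{f:code}
There are constants $0<\kappa<1/4$ and $c_0\in\mathbb N$ such that, for all large $h$, some binary linear code of dimension $h$ and length $2^{c_0}h$ can be constructed, and decoded from a $\kappa$ fraction of errors, in time $\poly(h)$.
\end{fact}

\begin{fact}\label{f:bias}
For $r\le2n$ and any $w'$, there is a polynomial-time map $\gamma\colon\{0,1\}^{w'}\to\F_2^r$ with the following property. If $B\subseteq\F_2^r$ has density at most $\kappa/4$, then $\Pr_v[x+\gamma(v)\in B]\le\kappa/2$ for all but an $O(n^22^{-w'})$ fraction of $x$. If $r\le w'$, this holds for all $x$.
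\end{fact}

Indeed, take a generator of bias $O(n2^{-w'/2})$ \cite{AGHP} and apply Parseval's identity and Chebyshev's inequality. If $r\le w'$, take a projection.

\begin{lemma}[Prediction]\label{lem:guess}
For every $h$ there are a linear code $\Code$ on $h$-bit messages, of length $\poly(h,n)$, and a randomized $\poly(h,n)$-time algorithm $\Guess$, with the following property. Suppose $C$ rejects $(\Code(X_1)_e,\dots,\Code(X_n)_e)$ for every position $e$. Then for some $j$,
\[
\Pr[\Guess(X_1,\dots,X_{j-1})=X_j]\ge n^{-4}.
\]
\end{lemma}
\begin{proof}
Concatenate Reed--Solomon and Hadamard codes, so that the codewords with agreement $\frac12+\frac1{4n}$ with any word can be listed in polynomial time and number $O(n^2)$ by the Johnson bound (see \cite{STV}).

Let $\pi_j$ be the probability that $C$ rejects when $e$ is random and the bits after the $j$th are replaced by random bits. Then $\pi_0\le1/2$ and $\pi_n=1$, so $\pi_j-\pi_{j-1}\ge1/(2n)$ for some $j$. For each $e$, choose bits $j,\dots,n$ at random. Predict the chosen $j$th bit if $C$ rejects, and its complement otherwise. The expected agreement with $\Code(X_j)$ is $\frac12+\pi_j-\pi_{j-1}$. So the agreement is at least $\frac12+\frac1{4n}$ with probability $\Omega(1/n)$. Output a random member of the decoded list.
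\end{proof}

\subsection{The Generator}

We recurse on tables $f$ of level $r$ with fiber $\Theta\times\{0,1\}^{w'}$. An entry of such a table has $N=r+\log|\Theta|+w'$ \emph{index bits}, and initially $N\le2n$. When $d$ steps of recursion remain, a \emph{seed} consists of $N$ index bits and $c_0d$ further bits. Besides $\Gen(f)$, we define for each seed $s$ a short string $H(f;s)$, the \emph{sketch}. Both are linear in $f$.

Each step below multiplies $N$ by at most $1-\kappa/200$, so $d^*=O(L)$ steps suffice. Put
\[
\delta_0=n^{-14d^*-1},\qquad \delta_d=n^{14d}\delta_0 .
\]

\paragraph{Base case.} Let $c_1$ be a large constant. If $N\le c_1L^2$, then $\Gen(f)$ is empty, and $H(f;s)$ is the whole table translated by the index bits of $s$.

\paragraph{Short and long tables.}
Call $f$ \emph{short} if $r\le w'$, and \emph{long} otherwise. We re-read a short table as one with trivial $\Theta$, level $\lfloor N/2\rfloor$ and $w'=\lceil N/2\rceil$, keeping the old point coordinates among the new ones, and we put $a=0$. All tables that arise from a short table will be short.

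For a long table, let $a$ be the largest scale at most $r/2$. Long tables always have $w'\ge w\ge\log|\Theta|$. Hence $N\le3r$, and $a+w'\ge r/8$ because the next scale exceeds $r/2$.

Let $m$ be the largest power of two at most $N/72$. In both cases $r-a\ge m$ and $a+w'\ge3m$. We choose $c_1$ so that $2^m\ge1/\delta_0$, and identify $\F_2^m$ with $\GF(2^m)$.

\paragraph{Rows and slabs.}
Encode $f$ along the factor $\{0,1\}^{w'}$ using Fact~\ref{f:code}, obtaining $\tilde f$. Split a point as $(x',x'')$, where $x'$ is its first $a$ coordinates. With $\gamma$ from Fact~\ref{f:bias}, set
\[
g(x',x'',\theta,v)=\tilde f(x',x''+\gamma(v),\theta,v).
\]
Write $x''=(y,o)$ with $y\in\F_2^m$. The $a$-blocks $g_{y,o}$ are the \emph{rows}.

Fix $U\subseteq\GF(2^m)$ of size $n^6$. To the $n^7$ pairs $i=(j,u)\in[n]\times U$ assign distinct codewords $c_i\in\F_2^m$ from Fact~\ref{f:code}. For $i\ne i'$, an \emph{$(i,i')$-slab} is a subtable of $g$ obtained by fixing the coordinates of $y$ where $c_i$ and $c_{i'}$ differ. There are at least $\kappa m$ such coordinates. So rows and slabs have at most $N+c_0-\kappa m\le(1-\kappa/200)N$ index bits.

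Suppose $f$ is long and laddered. For each scale $a'\le a$, the $\Theta$-pieces of the $a'$-blocks of $g$ are sums of those of $f$. Hence rows and slabs are laddered, and all rows lie in one correctable space.

A seed for $f$ has the form $(y,o,\rho)$, where $\rho$ is a seed for a row. Let $\rho_1,\rho_2,\rho_3$ be the first three $m$-bit segments of $\rho$.

\paragraph{The output strings.}
For each seed $(y,o,\rho)$, with $\odot$ denoting bitwise product, put
\begin{equation}\label{eq:tuple}
y_{(j,u)}=y+c_{(j,u)}\odot\rho_1+u\rho_2,\qquad
X_j=\bigl(H(g_{y_{(j,u)},o};\rho)\bigr)_{u\in U}.
\end{equation}
The list $\Gen(f)$ contains $(\Code(X_1)_e,\dots,\Code(X_n)_e)$ for all seeds and all $e$. It also contains $\Gen$ of every row and every slab.

\paragraph{The sketches.}
Fix $\Pi\subseteq\GF(2^m)$ of size $1/\delta_0$. For a seed $(y,o,\rho)$ and $p\in\Pi$, put
\[
y^p=y+p\rho_1,\qquad z^p=\rho_2+p\rho_3 .
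\]
For a uniform seed, the pairs $(y^p,z^p)$ are uniform and pairwise independent. For distinct $i=(j,u)$ and $i'=(j',u')$, consider the string
\[
\bigl(y^p+(u+u')z^p,\;o,\;\rho\bigr).
\]
Its bits at the coordinates where $c_i$ and $c_{i'}$ differ name an $(i,i')$-slab. Its remaining bits form a seed for that slab. The sketch $H(f;(y,o,\rho))$ lists the resulting slab sketches for all $p,i,i'$. The displayed string is uniform, so each slab and its seed are uniform and independent.

\paragraph{Size.}
Every sketch has at most $h=2^{c_1L^2}(n^{14}/\delta_0)^{d^*}=2^{O(L^3)}$ bits. The rows partition $g$, and so do the slabs for each pair $(i,i')$. So the number $\beta_d$ of output strings per bit of $f$ satisfies
\[
\beta_d\le2^{c_0d}\poly(h,n)+2^{c_0}(n^{14}+1)\beta_{d-1}.
\]
This gives $\beta_{d^*}=2^{O(L^3)}$.

\paragraph{Structure.}
Regard $H$ and $\Gen$ as tables of level $r$, whose point is given by the point coordinates of the seed. We claim that both have the form $\sum_\alpha\Phi_\alpha(f\circ\alpha)$, with $2^{O(L^3)}$ invertible linear maps $\alpha$.

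The base sketch and the map $f\mapsto g$ are convolutions. Applying a map of the claimed form to all rows, or to all $(i,i')$-slabs, gives a map of the same form. The only other operation replaces $y$ by $y$ plus an $\F_2$-linear function of $\rho$. Once the seed bits other than the point coordinates are fixed, this is an affine bijection of the points, and its linear part does not depend on those bits.

For a short table, $\rho$ contains no point coordinates. By induction both maps are then convolutions after the re-reading, and hence also before it. For a long table, a step multiplies the number of linear parts by $O(n^{14}/\delta_0)=2^{O(L^2)}$. It multiplies the number of terms of each convolution by a moderate factor. There are $O(L)$ steps, so the claim and the first part of Theorem~\ref{thm:gen} follow.

In particular, every sketch in the recursion reads at most a moderate number $R$ of points. Each of these is uniform when the seed is uniform.

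\subsection{Reconstruction}

\begin{lemma}\label{lem:dec}
There is an efficient decoder that, given a seed, a sketch and a random string, outputs a circuit, with the following guarantee. Suppose $d$ steps remain, $f$ is short or laddered, and $\Gen(f)$ contains no solution. Then with probability at least $1-\delta_d$ over $s$ and the random string, the circuit obtained from $H(f;s)$ is $\eta\delta_0$-close to $f$. If $f$ is short, the same holds with equality in place of closeness.
\end{lemma}

Since $\delta_{d^*}=1/n$, the second part of Theorem~\ref{thm:gen} follows by reading one random sketch and decoding it.

\begin{proof}
The base case is immediate. For the inductive step, let $\tau_0=\kappa\eta\delta_0^2/(4R)$. To \emph{open} a row sketch means to decode it and then correct the result to accuracy $\tau_0$. When $a=0$ no correction is needed. A true sketch at a uniform seed opens to a table $\tau_0$-close to the row, except with probability $\delta_{d-1}$.

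\paragraph{Trials.}
To recover a target row $(y^*,o^*)$, make one trial for each $p\in\Pi$, with independent coins. Choose $i=(j,u)$ uniformly. Choose a row seed $\rho'$ with $\rho'_1=y^*+y^p$, with $\rho'_2=z^p$, and with its other bits uniform. For $i'=(j',u')$ put
\[
y_{i'}=y^*+(c_i+c_{i'})\odot\rho'_1+(u+u')z^p .
\]
These are the rows of \eqref{eq:tuple} for the unique seed $(y,o^*,\rho')$ with $y_i=y^*$. Where $c_i$ and $c_{i'}$ differ, $y_{i'}$ agrees with $y^p+(u+u')z^p$. So for $i'\ne i$, the row $(y_{i'},o^*)$ lies in a slab whose sketch we hold.

We \emph{look up} the sketch of that row at $\rho'$ as follows. Decode the slab, restrict to the row, and correct to accuracy $\tau_0$. From the result compute a sketch at a fresh uniform seed, and open it. From the opened table compute the sketch at $\rho'$. The fresh seed is there because $\rho'$ is correlated with the seed of the slab.

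Now run $\Guess$ on the looked-up $X_1,\dots,X_{j-1}$. \emph{Accept} if the guess agrees with the looked-up entries of $X_j$ at all $u'\ne u$. In that case open its entry at $u$. The recovered row is the bitwise majority of the tables opened in accepting trials.

\paragraph{Ideal trials.}
Suppose first that all look-ups are right. Give a trial the score $+1$ if the guess equals $X_j$, the score $-1$ if it differs from $X_j$ exactly at $u$, and $0$ otherwise. Call a target \emph{hard} if its expected score, over the seed and the coins, is below $n^{-6}$.

\begin{claim}
For each $o^*$, the hard $y^*$ have density less than $\kappa/8$.
\end{claim}
\begin{proof}
Suppose they form a set $Y$ of density $\mu\ge\kappa/8$. Choose $y,\rho',j$ uniformly, form \eqref{eq:tuple}, and run $\Guess$ once. Let $K$ count the $u$ with $y_{(j,u)}\in Y$, and let $S$ be the sum of their scores. For each $u$, the triple $(y_{(j,u)},\rho',j)$ is uniform. Hence $\Ex S<n^6\cdot\mu\cdot n^{-6}\le1$.

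On the other hand, $S\ge-1$ always. When the guess is right, $S=K$, and this has probability at least $n^{-5}$ by Lemma~\ref{lem:guess}. The $y_{(j,u)}$ are pairwise independent, so $\Pr[K<\mu n^6/2]\le4/(\mu n^6)$. Therefore
\[
\Ex S\ge\Bigl(n^{-5}-\frac4{\mu n^6}\Bigr)\frac{\mu n^6}2-1=\frac{\mu n}2-3,
\]
a contradiction.
\end{proof}

For a fixed target, the ideal scores are pairwise independent. If the target is not hard, their average is at least $n^{-6}/2$, except with probability $4n^{12}\delta_0$.

\paragraph{Real trials.}
Call a trial \emph{spoiled} if a look-up is wrong, or if the true sketch of the target at $\rho'$ would not open to accuracy $\tau_0$. Let the target be uniform. A look-up can fail in five ways.
\begin{enumerate}
\item The slab decodes badly. This has probability at most $\delta_{d-1}$.
\item The restriction is not $\eta$-close to the row. Given the seed, the row is uniform within its slab. By Markov's inequality this adds at most $\delta_0$.
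\item The fresh sketch is wrong. This adds at most $R\tau_0\le\delta_0$.
\item The true fresh sketch opens badly. This adds at most $\delta_{d-1}$.
\item The sketch at $\rho'$ computed from that opening is wrong. The seed $\rho'$ is uniform and independent of the row, the fresh seed and the coins of the opening. This adds at most $R\tau_0\le\delta_0$.
\end{enumerate}
The seed $\rho'$ is also independent of the target. So a trial is spoiled with probability at most $5n^7\delta_{d-1}$. At least an $n^{-6}/4$ fraction of trials are spoiled with probability at most $20n^{13}\delta_{d-1}$.

Suppose fewer are spoiled, and the average ideal score is at least $n^{-6}/2$. Then the unspoiled trials of score $+1$ outnumber all other accepting trials. The recovered row is therefore $(\tau_0/\delta_0)$-close to the truth. Call a row \emph{lost} if it is not this close. The expected fraction of rows that are lost but not hard is at most $21n^{13}\delta_{d-1}$. By Markov's inequality and the claim, at most a $\kappa/4$ fraction of rows are lost, except with probability $n^{14}\delta_{d-1}=\delta_d$.

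\paragraph{From rows to $f$.}
To compute $f(x',x'')$, read the recovered entries $g(x',x''+\gamma(v),\theta,v)$ for all $v$ and decode by Fact~\ref{f:code}. By Fact~\ref{f:bias}, lost rows affect more than a $\kappa/2$ fraction of the $v$ for at most an $O(n^22^{-w})\le\eta\delta_0/2$ fraction of points. By Markov's inequality, errors in the other rows do so for at most a $2\tau_0/(\kappa\delta_0)\le\eta\delta_0/2$ fraction of points. For a short table both fractions are zero, since $\gamma$ is a projection and rows have level $0$.

Each step multiplies the decoding time by a moderate factor, and there are $O(L)$ steps. So the decoder is efficient.
\end{proof}

\section{Narrow Derivations}\label{sec:der}

This section proves Lemma~\ref{lem:std} and Theorem~\ref{thm:der}. A function $\F_2^\ell\times S\to\F$ is regarded as a table with fiber $S\times[w]$.

\subsection{Technical Tools}

\begin{lemma}[Error reduction, cf.\ \cite{SS}]\label{lem:sweep}
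Take $t\le3L$ partitions of $\F_2^\ell\times S$ into efficiently listable parts. On each part fix a Reed--Solomon code over $\F$, with nonzero coordinate multipliers, of relative distance more than $\lambda$. Let $P_j$ average real functions over the parts of the $j$th partition. Put $\zeta=(\lambda/2)^{2t}/8$, and suppose $\|P_t\cdots P_1-\Ex\|^2\le\zeta$. Then the functions satisfying all these constraints form a $\zeta$-correctable space. Its nonzero members are nonzero on more than a $\zeta$ fraction of points.
\end{lemma}
\begin{proof}
A \emph{sweep} treats the partitions in order. On each part it replaces the word by the codeword at relative distance less than $\lambda/2$, if there is one. The successive error sets satisfy $1_{B_j}\le(2/\lambda)P_j1_{B_{j-1}}$. If $B_0$ has density $\mu\le\zeta$, then $B_t$ has density at most
\[
(2/\lambda)^{2t}\,\|P_t\cdots P_11_{B_0}\|^2\le(2/\lambda)^{2t}\bigl(\mu+\sqrt{\zeta\mu}\bigr)^2\le\mu/2 .
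\]
So $\lceil\log(|S|/\tau)\rceil=L^{O(1)}$ sweeps suffice, and one value of the result can be computed efficiently by recursion. For the last assertion, view the zero word as a corruption of a member of density at most $\zeta$. A sweep leaves the zero word unchanged and halves the error, so that member is zero.
\end{proof}

\begin{lemma}[Products]\label{lem:prod}
Consider the tables $f(x',x'')$ that lie in a fixed $\zeta_1$-correctable space for each fixed $x''$, and in a fixed $\zeta_2$-correctable space for each fixed $x'$. If $1/\zeta_2$ is moderate, they form a $(\zeta_1\zeta_2/2)$-correctable space.
\end{lemma}
\begin{proof}
For each $x''$, correct in $x'$ to accuracy $\tau\zeta_2/4$. This works for all but a $\zeta_2/2$ fraction of $x''$. Afterwards, all but a $\tau/2$ fraction of $x'$ have error at most $\zeta_2$ in $x''$. Correct in $x''$ to accuracy $\tau/2$.
\end{proof}

Call a map of $\F_2^\ell$ \emph{unitriangular} if it adds to each $x_i$ an affine function of $x_1,\dots,x_{i-1}$. A \emph{layout} on a moderate set $S$ is a partition of $S$ into groups $B$, each with a matrix $K_B$ over $\F$ of full row rank whose columns are indexed by $B$. The layout has \emph{density} $\rho$ if each $K_B$ has a distribution over column bases in which every column occurs with probability at most $\rho$.

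\begin{lemma}[Encoding by iteration]\label{lem:enc}
Given $t\le n+1$ layouts of density $\rho\le1/t$, with $t|S|+1<|\F|$, we can efficiently find nonzero scalars $\theta_{j,s}$ and disjoint sets $J_1,\dots,J_t\subseteq S$ of size at most $\rho|S|$, with the following property. Take any $t'\le t$, any $\ell\le n$, and any unitriangular maps $\alpha_{j,s}$. Impose
\begin{equation}\label{eq:checks}
\sum_{s\in B}\theta_{j,s}\,f(\alpha_{j,s}(x),s)\,K_B[s]=0
\end{equation}
for all $x$, all $j\le t'$ and all groups $B$ of layout $j$. Then any values $f$ outside $J=J_1\cup\dots\cup J_{t'}$ extend uniquely to a solution of \eqref{eq:checks}.

The values on $J$ are the last term of a sequence $p_0=0,p_1,\dots,p_{n^2}$. Here $p_{i+1}(x)$ is a fixed linear function of the values of $p_i$ and $f$ at $x$ and at the points $\alpha_{j,s}(x)$.
\end{lemma}
\begin{proof}
Layout $j$ defines a matroid on $S$, the direct sum of the column matroids of its matrices. By the density assumption, its rank function satisfies $r_j(S)-r_j(T)\le\rho|S\setminus T|$. So $\sum_j(r_j(S)-r_j(T))\le|S\setminus T|$ for every $T\subseteq S$. By the matroid union theorem, this condition guarantees disjoint bases $J_j$, and they can be found in polynomial time \cite{Edm}.

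Let $\theta_{j,s}=\theta$ for $s\in J_j$, and $\theta_{j,s}=1$ otherwise. Write \eqref{eq:checks} as $Kp=K'f$, where $p$ is the part on $J$. Let $K_0$ be the square scalar matrix obtained from $K$ by replacing each $\alpha_{j,s}$ with the identity. It is $\theta$ times an invertible block-diagonal matrix, plus a matrix independent of $\theta$. Its determinant is a nonzero polynomial in $\theta$ of degree at most $|S|$. Choose $\theta\ne0$ making it nonzero for every $t'$, and iterate
\[
p_{i+1}=K_0^{-1}\bigl((K_0-K)p_i+K'f\bigr).
\]
Give the multilinear monomial $\prod_{i\in I}x_i$ the weight $\sum_{i\in I}i$. If $\alpha$ is unitriangular and $g$ is a monomial, then $g-g\circ\alpha$ is a sum of monomials of smaller weight. Weights lie between $0$ and $\ell(\ell+1)/2<n^2$. So the $n^2$th power of $K_0^{-1}(K_0-K)$ vanishes. Thus $K$ is invertible and the iteration reaches $K^{-1}K'f$.
\end{proof}

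\begin{lemma}[Lifted codes, cf.\ \cite{GKS}]\label{lem:lift}
Let $e\le9$. The functions $\F_q^e\to\F$ of degree less than $(1-\eps)q$ on every line have a parity-check matrix of density $\rho=2^{-\Omega(L^4)}$.
\end{lemma}
\begin{proof}
Take a monomial with exponents below $q$. Suppose all its exponents have zeros in five consecutive bit positions $p,\dots,p+4$ among the top $L^4$. By Lucas's theorem, its restriction to a line is a combination of powers $u^j$, where $j$ is a sum of at most nine numbers below $q$ with those same zeros. Write
\[
j=cq+2^{p+5}j_1+j_0,\qquad c\le8,\quad 2^{p+5}j_1<q,\quad j_0\le9(2^p-1).
\]
Since $u^q=u$, we may replace $j$ by $2^{p+5}j_1+j_0+c$. As $j_0+c<2^{p+4}$, this exponent is below $q$ and has bit $p+4$ equal to zero. It is therefore less than $(1-\eps)q$.

All but a fraction $\rho=(1-2^{-45})^{\lfloor L^4/5\rfloor}$ of monomials have such zeros. So the code has codimension at most $\rho q^e$. It is invariant under translations, and a random translate of one column basis gives the required distribution.
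\end{proof}

\subsection{Standard Codes, Loading and Recoding}\label{sec:std}

\begin{proof}[Proof of Lemma~\ref{lem:std}]
Let $S=\F_D\times\F_D$, with elements $(u,v)$, and let $E=S\times[w]$. We use layouts $0,\dots,n$. Every group has size $D$ and carries a Reed--Solomon parity-check matrix with $\eps'D$ rows, so the density is $\eps'$. In layout $0$, a group fixes $u$, and the maps are the identity. In layout $j\ge1$, a group fixes $v$, and the map at $(u,v)$ is translation by
\[
\gamma_j(u,v)=\bigl(\mathrm{Tr}(uv),\mathrm{Tr}(uv^2),\dots,\mathrm{Tr}(uv^j),0,\dots,0\bigr).
\]
Apply Lemma~\ref{lem:enc}, and let $\cS_\ell$ be defined by layouts $0,\dots,\ell$. Item 1 is immediate.

Let $J\subseteq E$ consist of the bits of $J_0\cup\dots\cup J_n$, so $|J|\le(n+1)\eps'|E|$. Choose $M$ disjoint from $J$. The map $\Enc$ solves for the positions in $J_0\cup\dots\cup J_\ell$ and puts zeros in the other positions outside $M$. Its iteration uses only translations and linear combinations, which proves item 3.

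For correctability and item 2, the case $\ell=0$ is trivial. For $\ell\ge1$, apply Lemma~\ref{lem:sweep} to layouts $0$ and $\ell$. Both averaging operators commute with translations, so we treat each character $(-1)^{a\cdot x}$ separately. For $a=0$ their product is the global average. For $a\ne0$ its norm is $\|Q\|/D$, where
\[
Q_{u,v}=(-1)^{\mathrm{Tr}(u\,p(v))},\qquad p(v)=\textstyle\sum_i a_iv^i .
\]
The $(v,v')$ entry of $Q^{\mathsf T}Q$ is $D$ if $p(v)=p(v')$, and $0$ otherwise. Since $p$ is nonconstant of degree at most $n$, we get $\|Q\|^2/D^2\le n/D\le(\eps'/2)^4/8$. So Lemma~\ref{lem:sweep} applies with $\zeta=2^{-O(L^8)}>\eta$.
\end{proof}

For a table $g$ with fiber $M\times Y$, the \emph{pass along $M$} is the sequence of iterates $p_1,\dots,p_{n^2}$ for $\Enc(g)$. Each has fiber $J\times Y$ and is local in $g$ and its predecessor. We use two facts.
\begin{enumerate}
\item[(P1)] The fiber sizes of a pass sum to at most $n^4\eps'|M\times Y|$.
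\item[(P2)] Each $Y$-piece of an iterate is a sum of translates of $Y$-pieces of $g$. It inherits every linear constraint on those pieces that is invariant under the translations used.
\end{enumerate}
We will take
\[
\Lambda=M_0\times M_1\times M_2\times\Gamma\times Z,
\]
where $M_i\subseteq E_i$ are copies of $M\subseteq E$, and $\Gamma$ is defined below. Forms and $\Enc$ refer to $M_0$ unless we say otherwise. All tables below retain the factor $Z$, so their fibers have the shape required in a derivation.

\paragraph{Loading.} Make a pass along $M_0$. By (P2), the iterates are safe with respect to the factor $E$ of the input. By (P1), the width is at most $n^4\eps'|E||\Lambda|$.

\paragraph{Recoding.} Let $\bar a$ be a form of $a$. Take the pass along $M_1$ for $\bar a\circ\alpha$, and compose each iterate with $\alpha^{-1}$. Conjugating a translation by $\alpha$ gives a translation. So by (P2) these tables are safe with respect to $E_0$.

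They give local access to the encoding of $a\circ\alpha$ along $M_1$, which is protected with respect to $E_1$. Make a pass along $M_0$ on that encoding. Its iterates are safe by (P2), and the last one yields $\Enc(a\circ\alpha)$.

This works for any fiber $Y$ that has $M_0,M_1,Z$ as factors, and the width is at most $4n^4\eps'|Y|$.

\subsection{Two High-Rate Codes Whose Product Has Distance}

\paragraph{The group.}
Take two \emph{letters} of each \emph{height} $1,\dots,k$. A \emph{word} is a nonempty sequence of letters whose heights increase by exactly one at each step. Its height is that of its last letter. Form the $\F_q$-algebra with basis $1$ and the words, in which the product of two words is their concatenation if that is a word, and $0$ otherwise. The elements with constant term $1$ form a group $G$. Discarding the words of length at least four gives a quotient $G_0$, with $|G_0|\le q^{14k}=2^{O(L^7)}$.

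For $i\ge3$, there are $2^{i+1}-16$ words of height $i$ and length at least four. List the bits of the coefficients of these words in order of height. Those of height at most $i$ are exactly the first $s_i$. Keeping the first $\ell$ bits maps $G$ onto
\[
X=\F_2^\ell\times G_0 .
\]
Right multiplication adds to each coefficient an affine function of coefficients of smaller height. It therefore induces an action on $X$, of the form $(x,\omega)g=(\alpha_{\omega,g}(x),\omega g)$ with $\alpha_{\omega,g}$ unitriangular.

For a letter $d$, a \emph{$d$-line} is an orbit $\{\xi(1+ud):u\in\F_q\}$ in $X$. Let $A$ be $1$ plus the span of the letters of odd height, and define $B$ likewise with even height. A product of two letters of the same parity is zero. So $A$ and $B$ are subgroups of order $q^k$, and they act freely on $G_0$. By Hall's theorem, their left cosets in $G_0$ have a common transversal $S$. An $A$-invariant function on $X$ is the same as a function on $\F_2^\ell\times S$, and so is a $B$-invariant one.

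\paragraph{The two codes.}
Let $d$ be a letter of even height. Let $I_d$ be the span of the words consisting of $d$, possibly preceded by one letter and possibly followed by one. Then $\dim I_d\le9$, $I_d^2=0$ and $AI_dA=I_d$. So $H_d=(1+I_d)A$ is a group that acts freely on $G_0$. The $A$-orbits in an orbit $\xi H_d$ are the sets $\xi(1+\nu)A$, one for each $\nu\in I_d$. For $g\in A$,
\begin{equation}\label{eq:line}
(1+\nu)\,g\,(1+ud)=(1+\nu+u\,gdg^{-1})\,g .
\end{equation}
Thus along a $d$-line, the parameter $\nu$ runs through a line of $I_d$.

Define a layout on $S$ for $d$ as follows. There is one group for each coset $\omega H_d$ in $G_0$, with a fixed representative $\omega$. An element $s$ of the group equals $\omega(1+\nu)g$ for unique $\nu\in I_d$ and $g\in A$. Give it column $\nu$ of the matrix of Lemma~\ref{lem:lift}, and the map $\alpha_{\omega,(1+\nu)g}$.

Apply Lemma~\ref{lem:enc} to these $k$ layouts. This gives a space $\cK_A$ of $A$-invariant functions on $X$, whose values can be chosen freely outside a set $J_A\subseteq S$ of size at most $k\rho|S|$. The constraints say that on each $H_d$-orbit the function, multiplied by the scalars of the lemma, lies in the lifted code. By \eqref{eq:line}, there are nonzero scalars $\theta_d(\omega)$ such that every $f\in\cK_A$ satisfies
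\begin{equation}\label{eq:deg}
\theta_d(\omega)f(x,\omega)\ \text{ has degree less than }(1-\eps)q\text{ on every $d$-line}
\end{equation}
for each $d$ of even height. Exchanging parities gives $\cK_B$, $J_B$, and scalars for the letters of odd height.

Choose $\Gamma\subseteq S\setminus(J_A\cup J_B)$ of size $|S|/2$, and put $\Theta'=E\times G_0\times[w]$. Let $\cP_i$ be the space of functions $X\to\F$ that satisfy \eqref{eq:deg} for all letters of height at most $i$. Write $\ell_i=\min(s_i,\ell)$.

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item The pointwise product of a member of $\cK_A$ and a member of $\cK_B$ lies in $\cP_k$.
\item $\cP_i$ is invariant under translations of $x$ that fix its first $\ell_{i-1}$ coordinates.
\item Membership in $\cP_i$ is one and the same condition on each $\ell_i$-block. This condition defines a $2^{-O(L^5)}$-correctable space.
\end{enumerate}
\end{lemma}
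\begin{proof}
For (1), on any line one factor is constant and the other satisfies \eqref{eq:deg}.

A move along a line of height at most $i$ changes only coefficients of height at most $i$. The change depends only on coefficients of height less than $i$. The scalars depend only on $\omega$. This proves (2) and the first part of (3).

For correctability, fix all coefficients of height above $i$, including those in $G_0$. List the letters $d_1,\dots,d_{2i}$ by height. Let $P_j$ average over $d_j$-lines. Let $Q_j$ average over all coefficients of words ending in one of $d_1,\dots,d_j$. We claim that
\[
\|P_jQ_{j-1}-Q_j\|\le q^{-1/2}.
\]
Let $h=Q_{j-1}h$, and fix the coefficients of words ending in letters after $d_j$. Then $h$ depends only on the coefficient $c$ of $d_j$ and on the vector $y$ of coefficients of longer words ending in $d_j$. Along a line these become $(c+u,\,y+uz)$, where $z$ lists the coefficients of the corresponding prefixes. For uniform $y$ and $z$, the $q$ vectors $y+uz$ are uniform and pairwise independent. This remains true when some bits of $y$ are discarded. So for each $c$, the line average has mean $Q_jh$ and variance at most $\Ex h^2/q$. This proves the claim.

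By telescoping, $\|P_{2i}\cdots P_1-\Ex\|^2\le4k^2/q\le(\eps/2)^{4k}/8$. Apply Lemma~\ref{lem:sweep}.
\end{proof}

\subsection{Multiplication: Proof of Theorem~\ref{thm:der}}

We are given forms of registers $a$ and $b$. For each element of $M_0\times M_1\times M_2\times Z$, view $a$ as an $\F$-valued function on $\F_2^\ell\times\Gamma$. Extend it to $\hat a\in\cK_A$ with zeros on $S\setminus(\Gamma\cup J_A)$. Extend $b$ to $\hat b\in\cK_B$ likewise. The product $P=\hat a\hat b$ has fiber
\[
M_0\times M_1\times M_2\times G_0\times[w]\times Z .
\]
Its restriction to $\Gamma$ is $ab$, so it suffices to yield $\Enc(P)$. The derivation has four steps. The long tables $\hat a$, $\hat b$ and $P$ are never among its tables.

\paragraph{Step 1: the parity symbols of $\hat a$ and $\hat b$.}
Let $p_0,p_1,\dots,p_{n^2}$ be the iterates of Lemma~\ref{lem:enc} for $\hat a$. Their fibers have size at most $2k\rho w|\Lambda|\le|\Lambda|$. Given $\Enc(p_i)$, recode it and the form of $a$ under each of the at most $k|G_0|+1$ maps of the iteration. By linearity, $\Enc(p_{i+1})$ is then local in the tables so far. Append it as a safe table. Do the same for $\hat b$.

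Now $P$ is local in the inputs and the tables so far. This step has width
\[
O\bigl(n^2k\rho w+n^6k|G_0|\eps'\bigr)|\Lambda| .
\]

\paragraph{Step 2: from the product code to the standard code.}
Let $U_i$ be the encoding of $P$ by the standard code acting on the last $\ell-\ell_i$ coordinates of $x$. It is taken along $M_1$ for odd $i$ and along $M_2$ for even $i$. Since $\ell_k=\ell$, the table $U_k$ is local in $P$.

For $i=k,k-1,\dots,4$, make a pass on $U_i$ along the other one of $M_1,M_2$, acting on the last $\ell-\ell_{i-1}$ coordinates. The last iterate contains the parity symbols of $U_{i-1}$, so $U_{i-1}$ is local in that iterate and $P$. The iterates of these passes, extended by zeros from $M_0$ to $E_0$, are the exposed tables.

We check their coding properties. In the fiber of an iterate of pass $i$, take
\[
\Omega=E_0\times(E\times G_0\times[w])\times W,
\]
where $E$ is the factor along which $U_i$ is encoded and $W$ comes from $Z$. All translations used for $U_i$ and for this pass fix the first $\ell_{i-1}$ coordinates. By (P2) and Lemma~\ref{lem:P}(1,2), the iterate satisfies the constraints of $\cP_i$. By (P2), it also satisfies the standard constraints of $U_i$ in the last $\ell-\ell_i$ coordinates.

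So for every $j\ge\ell_i$, Lemmas~\ref{lem:prod} and~\ref{lem:P}(3) place the $(E_0\times\Theta')$-pieces of its $j$-blocks in one $2^{-O(L^8)}$-correctable space. For a scale $s_j<\ell_i$, the constraints of $\cP_j$ provide such a space. Hence each $\Omega$-piece lies in a correctable space and has laddered halves.

\paragraph{Step 3: the output.}
Since $\ell_3=0$, the table $U_3$ is protected with respect to $E_1$. Make a pass on it along $M_0$. The iterates are safe, and they yield $\Enc(P)$.

\paragraph{Step 4: safe copies of the exposed tables.}
Repeat the passes of Step 2 with $\Enc(P)$ in place of $P$. By (P2), the new iterates are protected with respect to $E_0$. The passes treat each element of $E_0$ separately, so the strips of the new iterates are exactly the exposed tables. We therefore have a derivation.

\paragraph{Width.}
Steps 3 and 4 consist of at most $k$ passes on tables with fibers of size at most $4w|G_0||\Lambda|$. By (P1), the whole derivation has width at most
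\[
n^{O(1)}\bigl(\rho+|G_0|\eps'\bigr)|\Lambda|
= n^{O(1)}\bigl(2^{-\Omega(L^4)}+2^{O(L^7)-L^8}\bigr)|\Lambda|
=2^{-\Omega(L^4)}|\Lambda| .
\]
The bounds for loading and recoding fit the same choice of $\sigma$.

\paragraph{Downward self-reducibility.}
Begin with Step 1, whose tables are all safe. Each entry of $\hat a(x)$ is zero, or is an entry of $a$ or of $p_{n^2}$ at $\alpha(x)$, for one of at most $|G_0|$ affine bijections $\alpha$. So recoding gives $\Enc(\hat a)$, and likewise $\Enc(\hat b)$.

Split $G_0$ into sets of size $|\Gamma|$, and fix a bit position in $[w]$. This cuts the two encodings into forms of registers. Multiplication in $\F$ is $\F_2$-bilinear, so sums of halfwise products of these forms give a safe table that extends $P$. Recoding it under the identity gives $\Enc(P)$.

Now carry out Step 4. Its strips supply the tables of Step 2, so Step 3 can follow. Every table in this sequence is safe, and the sequence contains all safe tables of the derivation. This proves Theorem~\ref{thm:der}, and with it Theorem~\ref{thm:main}. \qed

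\end{document}
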